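\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\a}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\allowdisplaybreaks

\title{Phase coexistence for Glauber-Kawasaki dynamics\\ with long jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

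\begin{abstract}
\noindent
We study attractive Glauber-Kawasaki dynamics on $\Z$ with one or several types of particles, jump rates proportional to $|x-y|^{-1-\a}$, $0<\a<1$, and strictly positive creation and removal rates. Detailed balance is not assumed. Suppose that the hydrodynamic equation is bistable and has a standing front. We prove that, at every sufficiently large fixed stirring speed, the infinite system has two stationary measures, after a small correction of one rate. No correction is needed for symmetric models. In particular, two competing species which annihilate on contact break their symmetry spontaneously. The proof is a multiscale analysis of microscopic fronts which makes no use of a Gibbs structure.
\end{abstract}

\section{Introduction}

Glauber-Kawasaki dynamics were introduced by De Masi, Ferrari and Lebowitz \cite{DFL} as microscopic models for reaction-diffusion equations. Sharp interfaces have been derived from them in several settings. De Masi, Funaki, Presutti and Vares \cite{DFPV} proved that two species which kill each other segregate, and Funaki and Tsunoda \cite{FT} obtained motion by mean curvature for a bistable reaction. In such theorems the ratio of stirring to reaction diverges, and the volume and the time horizon are tied to it. In \cite{DFPV}, for instance, the jump rate is $N^2$ and the killing rate is at most of order $\sqrt{\log N}$.

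This leaves a basic question. Are the macroscopic phases of a bistable model true phases of the particle system, at \emph{fixed} rates, in infinite volume and for all times? If particles are created and removed at positive rates, each phase nucleates droplets of the other one, of every size. Their fate is decided by forces much smaller than the error of any hydrodynamic approximation.

The known results concern the case where one phase invades the other. Durrett and Neuhauser \cite{DN} showed, for models with fast stirring, how the sign of the front speed selects the stationary state. Brassesco, Presutti, Sidoravicius and Vares \cite{BPSV} proved ergodicity in one dimension in the presence of a metastable well. At the point of balance the usual ways of proving coexistence are not available. The theorems of Dyson \cite{Dy} and Fr\"ohlich and Spencer \cite{FS} on long range chains, and that of Lebowitz, Mazel and Presutti \cite{LMP} on Kac potentials, are about Gibbs measures. The theorems of Toom \cite{To} and G\'acs \cite{Ga} do not need reversibility, but they rest on the erosion of droplets at a linear speed, whereas our fronts do not move.

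We prove coexistence at the point of balance on the line, for the long jumps of \cite{Ja} with exponent $0<\a<1$. Apart from the endpoint $\a=1$, this is the whole range in which the Ising chain with couplings $|x-y|^{-1-\a}$ has a phase transition. As far as we know, it is the first proof of a phase transition for a Glauber-Kawasaki dynamics with positive rates and fast stirring. We do not settle the cases $\a\ge1$, nor that of nearest neighbor stirring in dimension two or more.

\subsection{Model}

There are $m\ge1$ types of particles. A \emph{site} is a pair $(i,x)\in\{1,\dots,m\}\times\Z$, and a configuration $\si$ assigns $0$ or $1$ to each site. Let $p(x)=|x|^{-1-\a}$ for $x\ne0$, with $0<\a<1$, and let $d_1,\dots,d_m>0$. The generator is
$$
\cL_{N,h}=N^\a\cL_0+\cL_G+h\cL_C .
$$
Under the Kawasaki part $\cL_0$, a particle at $(i,x)$ jumps to $(i,y)$ at rate $d_ip(y-x)$ if that site is empty. The Glauber part is
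$$
(\cL_GF)(\si)=\sum_{x\in\Z}\sum_{\phi\in\mathcal R}r_\phi\{F(\phi_x\si)-F(\si)\}.
$$
Here $\mathcal R$ is a finite family of maps of configurations, each reading and changing finitely many sites, and $\phi_x$ is the translate of $\phi$ by $x$. Finally, $\cL_C$ fills each site of type $1$ at unit rate. Thus the \emph{field} $h$, a small number of either sign, changes the creation rate of type $1$.

For $u\in[0,1]^m$ let $f_i(u)$ be the mean of $\cL_G\si_{i,0}$ under the Bernoulli measure with densities $u$. On the spatial scale $N$, the hydrodynamic equation for $h=0$ is
\begin{equation}\label{eq:hydro}
\partial_tu=\A u+f(u),\qquad (\A u)_i(r)=d_i\int_\R\frac{u_i(r+z)-u_i(r)}{|z|^{1+\a}}\,dz .
\end{equation}

\subsection{Main result}

Inequalities between vectors are understood componentwise. Our assumptions are the following.
\begin{itemize}
\item[(A1)] The maps in $\mathcal R$ are increasing. The family $\mathcal R$, with its rates, is invariant under $x\mapsto-x$. For every $i$ it contains, with positive rates, the map which fills $(i,0)$ and the map which empties it.
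\item[(A2)] The smallest and the largest zero of $f$ satisfy $\rho^-<\rho^+$, and both are linearly stable. For $i\ne j$ we have $\partial_jf_i>0$ on $(0,1)^m$.
\item[(A3)] There is a stationary solution $U$ of \eqref{eq:hydro}, with two bounded derivatives, such that $U'<0$, $U(-\infty)=\rho^+$ and $U(+\infty)=\rho^-$.
\end{itemize}
The model is called \emph{symmetric} if $\cL_{N,0}$ is invariant under the exchange of particles and holes composed with some permutation of the types.

\begin{theorem}\label{thm:main}
Assume (A1)--(A3). There is $c>0$ such that, for every sufficiently large $N$, the following holds for some $h_N$ with $|h_N|\le N^{-c}$. \\
{\rm (1)} The process generated by $\cL_{N,h_N}$ has two distinct translation invariant stationary measures $\mu_N^-$ and $\mu_N^+$. Their densities tend to $\rho^-$ and $\rho^+$ as $N\to\infty$. \\
{\rm (2)} If the model is symmetric, one can take $h_N=0$.
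\end{theorem}

For one type of particles, (A3) is Maxwell's equal area rule.

\begin{cor}\label{cor:one}
Let $m=1$, and let the flip rates be positive, attractive, of finite range, and invariant under translations and reflection. Write $f=-G'$. Suppose that the smallest and the largest critical point of $G$ are nondegenerate and are its two global minima, with no other global minimum. Then the conclusion of Theorem \ref{thm:main} holds.
\end{cor}

An example is the model of \cite{DFL}. With spins $s_x=\pm1$, its flip rates are $1-g s_x(s_{x-1}+s_{x+1})+g^2s_{x-1}s_{x+1}$. For $1/2<g<1$ and fast long range stirring it has a spontaneous magnetization.

The second application adds births and deaths to the two-component model of \cite{DFPV}. This gives a particle version of the competition system of \cite{DHMP}.

\begin{cor}\label{cor:two}
Let $m=2$ and $d_1=d_2$. Two particles of different types at the same position annihilate at rate $K$. Particles of each type immigrate at rate $\la_0>0$, give birth onto each neighboring position at rate $\la_1/2$, and die at rate $\la_2>0$, subject to exclusion within each type. Suppose that
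$$
\varsigma:=1-\frac{\la_0+\la_2}{\la_1}>0,\qquad K>\la_1+\frac{4\la_0}{\varsigma^2}.
$$
Then, for all large $N$, the process with $h=0$ has a stationary measure in which type $1$ is denser than type $2$, and another in which the opposite holds.
\end{cor}

The idea of the proof is as follows. Across a droplet of length $D$, the long jumps push each of its two fronts with a force of order $D^{-\a}$. For $\a<1$ this should dominate the diffusive fluctuations of the fronts. To justify this we must show, at every scale, that a front stays thin, has a negligible speed of its own, and responds to an arbitrarily weak force. These properties are themselves threatened by smaller droplets, so they are proved together by induction.

Section \ref{sec:hydro} contains the initial step and Section \ref{sec:scheme} the induction hypotheses. In Section \ref{sec:memory} we prove that the phases forget perturbations. In Section \ref{sec:position} we construct a position of the front which is a martingale and which is strictly increased by a single particle. It is used in Section \ref{sec:motion} to control the motion of fronts. Section \ref{sec:proof} closes the induction and chooses $h_N$, and Section \ref{sec:examples} proves the corollaries. The hierarchy of sparse errors is in the spirit of \cite{Ga}, and the surgery in Proposition \ref{prop:response} is in the spirit of \cite{AG}.

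\section{Estimates at the hydrodynamic scale}\label{sec:hydro}

{\bf Notation:} $C$ and $c$ are positive constants which do not depend on $N$, $h$ or the levels introduced later. The letter $q$ is a positive exponent which depends only on $\a$. All three may change from line to line, and $N$ is always large. We set
$$
\theta=\a(1-\a)/1000,\qquad w_R(x)=(R+|x|)^{-1-\a},\qquad w=w_1 .
$$
In this section $h$ may depend on the position, and $|h|\le N^{-\theta}$.

\subsection{Graphical construction}

We use independent Poisson marks. A reaction mark applies a map $\phi_x$, with $h$ included in the creation rate. A jump mark $y\to z$, between sites of type $i$, has rate $N^\a d_ip(z-y)$. It moves a particle from $y$ to $z$ if this is possible. All marks act as increasing maps. A mark \emph{touches} the sites that it reads or changes, so each site is touched at rate at most $CN^\a$. For one process, or for an ordered pair, we may replace the jump marks by stirring without changing the law.

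An adapted process is \emph{admissible} in an interval $\La$ if its coordinates in $\La$ change only at the marks and according to the rules. Outside $\La$ it is arbitrary. The \emph{lower} and \emph{upper} processes in $\La$ are the admissible processes equal to $0$ and to $1$ outside $\La$. Every admissible process with the same initial values in $\La$ lies between them. The lower process ignores jump marks which start outside $\La$. Hence, given their initial states, lower processes in intervals separated by more than the range of the reactions are independent. The same holds for upper processes.

\begin{lem}\label{lem:insert}
Consider the process on $\Z$, or a lower or upper process, or a pair of these driven by the same marks. Let $E$ be an event which depends only on times $t\ge1$. If the initial states $\si,\si'$ differ at one site, then $\P_{\si'}(E)\le CN\,\P_\si(E)^{1/2}$.
\end{lem}

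\begin{proof}
Suppose that no mark touches that site during $[0,\e]$. Inserting one creation or removal mark there turns the evolution of $\si$ into that of $\si'$. Thus $\P_{\si'}(E)\le CN^\a\e+C\e^{-1}\P_\si(E)$. Take $\e=\P_\si(E)^{1/2}$.
\end{proof}

\subsection{Approximation by the discretized equation}

Let $\A_N$ be the generator of one particle under $N^\a\cL_0$, and let $S_t=e^{t\A_N}$. By Fourier inversion, and because the kernel is symmetric and unimodal,
\begin{equation}\label{eq:kernel}
S_t(y,z)\le \frac{C}{Nt^{1/\a}},\qquad \sum_z|S_t(y,z)-S_t(y',z)|\le \frac{C|y-y'|}{Nt^{1/\a}} .
\end{equation}
Put $\psi_\La(y)=(1+\mathrm{dist}(y,\La^c)/N)^{-\a}$. Over a bounded time, the walk from $y$ leaves $\La$ with probability at most $C\psi_\La(y)$, and $S_t\psi_\La\le C\psi_\La$.

We use the following theorem of \cite{BBL}: the symmetric exclusion process with a deterministic initial state is negatively associated at every time.

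\begin{lem}\label{lem:stir}
At time $\e$, the law of a fixed number of labelled stirred particles is within $C/(N^\a\e)$, in total variation, of the law of independent walks.
\end{lem}

\begin{proof}
Use the unscaled time $t=N^\a\e\ge2$. Let $G_r$ be the evolution, for time $r$ under the independent walks, of a function with $|G|\le1$. The difference of the two generators applied to $G_r$ is a sum over pairs of particles of the same type. A pair at $y,z$ contributes
$$
d_ip(y-z)\{G_r(y,z)+G_r(z,y)-G_r(y,y)-G_r(z,z)\}.
$$
By \eqref{eq:kernel}, the braces are at most $C(1\wedge|y-z|r^{-1/\a})^2$ in absolute value. By negative correlation, the pair is at any given distance at time $t-r$ with probability at most $C(t-r)^{-1/\a}$. The mean contribution is therefore at most $Ct^{-1/\a}/(1+r)$ for $r\le t/2$, and at most $Cr^{-1-1/\a}$ for $r\ge t/2$. Its integral over $r$ is at most $C/t$.
\end{proof}

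Let $u$ solve the discretized equation on the whole lattice,
\begin{equation}\label{eq:discrete}
\partial_tu=\A_Nu+f(u)+h(1-u_1)e_1,\qquad u(0)=\si_0 .
\end{equation}
This system is cooperative and satisfies the comparison principle.

\begin{lem}\label{lem:hydro}
Fix $t_0$. If $\si_t$ is admissible in $\La$, $t\le t_0$ and $N^{-\a/4}\le\e\le1$, then for every site $y$
$$
\P\big(|S_\e\si_t(y)-u(t+\e,y)|>C(\e+\psi_\La(y))\big)\le 2\exp(-\e^{2+1/\a}N).
$$
\end{lem}

\begin{proof}
It suffices to treat the lower and upper processes. Let $\|\cdot\|$ be the $L^n(\P)$ norm, with $n=\e^{2+1/\a}N$. Put $g(\si)_y=(\cL_G+h\cL_C)\si_y$, and let $\bar f$ be the reaction term of \eqref{eq:discrete}. Apply Dynkin's formula with the kernel killed outside $\La$, and then replace it by the free kernel. This gives
\begin{equation}\label{eq:dynkin}
S_\e\si_t(y)=S_{t+\e}\si_0(y)+\int_0^tS_{t+\e-s}\,g(\si_s)(y)\,ds+M+O(\psi_\La(y)).
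\end{equation}
The jumps of the martingale $M$ are at most $C/(N\e^{1/\a})$. By the energy identity for $S_t$, so is its predictable variation. Freedman's inequality gives $\|M\|\le C\e$.

Next we claim that, for $s\ge\e$,
\begin{equation}\label{eq:replace}
\big\|S_{t+\e-s}\big[g(\si_s)-\bar f(S_\e\si_{s-\e})\big](y)\big\|\le C(\e+\psi_\La(y)).
\end{equation}
Let $\tilde\si$ be obtained from $\si_{s-\e}$ by stirring alone during $[s-\e,s]$. It can differ from $\si_s$ only at sites whose stirring path has met a reaction mark or has left $\La$. The indicator of these sites satisfies a formula like \eqref{eq:dynkin}, over a time $\e$ and starting from zero in $\La$. So we may replace $\si_s$ by $\tilde\si$ in \eqref{eq:replace}.

Now $g$ is a linear combination of local monomials. The translates of each monomial split into finitely many families with disjoint supports. By negative association, Hoeffding's inequality applies to each family and bounds its fluctuation by $C\e$. By Lemma \ref{lem:stir} and \eqref{eq:kernel}, the conditional mean of $g(\tilde\si)$ is $\bar f(S_\e\si_{s-\e})+O(\e)$. This proves \eqref{eq:replace}.

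Subtract Duhamel's formula for $u$ from \eqref{eq:dynkin}. Gronwall's inequality bounds
$\sup_y\|S_\e\si_t(y)-u(t+\e,y)\|/(\e+\psi_\La(y))$ by a constant. Markov's inequality concludes the proof.
\end{proof}

The density $\pi$ of discrepancies of an ordered pair satisfies $\partial_t\pi\le\A_N\pi+C\sum\pi(y')$, where $y'$ runs over the sites within a fixed distance. Consequently, over a bounded time,
\begin{equation}\label{eq:updown}
\P(\text{the lower and upper processes in $\La$ differ at }y)\le C\psi_\La(y).
\end{equation}

\subsection{Barriers}

The following barriers are of the type introduced in \cite{FM}. By (A2) there are vectors $\Theta^\pm>0$ with $Df(\rho^\pm)\Theta^\pm<0$. Let $\Theta(r)>0$ be smooth and equal to $\Theta^\pm$ near $\mp\infty$. For some $c_0>0$ we have $\A\Theta+Df(U)\Theta\le-2c_0\Theta$ outside a compact interval, which we call the core. Let $0\le\chi\le1$ be smooth, compactly supported and equal to $1$ on the core.

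\begin{lem}\label{lem:barrier}
There are constants $M,c_1,c_2,c_3>0$ with the following property. For small $\la,\varrho\ge0$ put $a(t)=c_3\la t-M\varrho(1-e^{-c_0t})$ and
$$
\Phi(t,r)=\big(U+c_1\la\chi e_1-(c_2\la+\varrho e^{-c_0t})\Theta\big)(r-a(t)).
$$
If $h\ge\la/2$ on the support of $\chi(\cdot-a(t))$ and $h\ge-\la^2$ everywhere, then
$$
\A\Phi+f(\Phi)+h(1-\Phi_1)e_1-\partial_t\Phi\ge c\la .
$$
The constant $c_3$ can be taken arbitrarily small. Reversing the signs gives supersolutions.
\end{lem}

\begin{proof}
Expand around $U$ and neglect the terms which are quadratic in $\la$ and $\varrho e^{-c_0t}$. Outside the core, the term containing $\Theta$ contributes at least $c_0(c_2\la+\varrho e^{-c_0t})\Theta$. In the core it contributes at least $-C(c_2\la+\varrho e^{-c_0t})$.

The motion contributes $a'U'$. For large $M$ this pays for $C\varrho e^{-c_0t}$ in the core, and it costs at most $Cc_3\la$.

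The bump contributes $c_1\la\,\partial_1f_i(U)\chi$ to the components $i\ne1$. To the first component it contributes a nonnegative amount off the support of $\chi$, and at least $-Cc_1\la$ on it. There the field contributes at least $c\la$. It remains to choose $c_3\ll c_2\ll c_1\ll1$.
\end{proof}

On bounded Lipschitz functions of $x/N$, the operators $\A_N$ and $\A$ differ by $O(N^{\a-1})$. So these barriers apply to \eqref{eq:discrete} up to that error.

\subsection{Cells and the initial estimates}

Divide $\Z$ into consecutive blocks of $\lfloor\e_0N\rfloor$ positions, called \emph{cells}. A cell is \emph{plus} if its vector of densities is at least $\rho^+-\e_*$, and \emph{minus} if it is at most $\rho^-+\e_*$. From now on lengths are measured in cells, and time in units of $t_0$. Statements about plus cells have counterparts for minus cells, and statements about left and right have mirror images. We use these without comment.

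\begin{prop}\label{prop:base}
One can choose $\e_*,\e_0>0$, $t_0\ge1$ and integers $1\le b_0\le L_0/20$ so that the following hold. \\
{\rm (1)} If the process is admissible in $[-L_0,L_0]$ and initially plus there, then cell $0$ is plus at time $1$ with probability at least $1-e^{-cN}$. \\
{\rm (2)} Let the process be admissible in $[-3L_0,3L_0]$, initially plus on $[-3L_0,-20b_0]$ and minus on $[20b_0,3L_0]$. With probability at least $1-e^{-cN}$, there is $|x|\le L_0$ such that at time $1$ it is plus on $[-2L_0,x-b_0]$ and minus on $[x+b_0,2L_0]$. \\
{\rm (3)} Let $\si\le\si'$ differ at one site of cell $0$. Let $k(x)$ be the mean number of discrepancies in cell $x$ at time $1$. Then $k\le Cw$. If $\si$ is plus on $[-L_0,L_0]$, or $\si'$ is minus there, then $\sum_xk(x)\le1/16$. \\
{\rm (4)} Let $N^{-40\theta}\le\la\le N^{-20\theta}$. Suppose that $h\ge\la/2$ on the cells $|x|\le\la^{-1/4}$ and $h\ge-\la^2$ everywhere. If the process is initially plus on $[-N,-b_0]$, then at time $\lceil\la^{-5/4}\rceil$ it is plus on $[-N/2,c\la^{-1/4}]$, with probability at least $1-\exp(-N^{(1+\a)/2})$.
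\end{prop}

\begin{proof}
In this proof $t$ and $r$ are the variables of \eqref{eq:hydro}. Choose $\e_*$ small, so that in particular $\rho^\pm\mp2\e_*$ is attracted to $\rho^\pm$ by $\dot u=f(u)$. Choose $\e_0$ so small that, by \eqref{eq:kernel}, a plus initial state gives $u\ge\rho^+-2\e_*$ at some short time.

Changing the initial state outside the window $\La$ changes $u$ by at most $C\psi_\La$. Since $L_0$ is chosen last, we may assume that the hypotheses of (1)--(3) hold on the whole line. The cell averages of $\si$ and $S_\e\si$ are uniformly close for small $\e$. By Lemma \ref{lem:hydro}, it therefore suffices to prove (1) and (2) for $u$, with $\e_*/2$ in place of $\e_*$.

(1) Compare $u$ with spatially constant solutions. These show that, after a bounded time, $u$ is as close to $\rho^+$ as we wish. They also show that every solution enters any given neighborhood of $[\rho^-,\rho^+]$ in a bounded time.

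(2) We use the squeezing argument of \cite{Ch}. Errors which vanish as $N\to\infty$ are omitted. By the preceding remarks and Lemma \ref{lem:barrier} with $\la=0$, for any $\varrho>0$ we have, after a bounded time,
$$
U(\cdot-a)-\varrho\le u\le U(\cdot-a')+\varrho ,
$$
where $a'-a$ is bounded independently of $\varrho$. Suppose that $a'-a\ge1$. Then one of the functions $u_1-U_1(\cdot-a)$ and $U_1(\cdot-a')-u_1$ has integral at least $c$ over $[a,a+1]$. Assume that it is the first; the other case is symmetric.

The difference $u-U(\cdot-a)$ solves a linear cooperative system whose off-diagonal coefficients are bounded below. A time $1$ later it is therefore at least $c(R)-C\varrho$ on $|r-a|\le R$, and at least $-C\varrho$ everywhere. For some small $s=s(R)>0$ this gives
$$
u\ge U(\cdot-a-s)-C\varrho-s\sup_{|r|\ge R-1}|U'(r)| .
$$
Choose $R$ large and then $\varrho\ll s$. Lemma \ref{lem:barrier} restores the original inequalities after a bounded time, with $a'-a$ reduced by $s/2$. After finitely many rounds $a'-a\le1$. From then on the barriers keep $a'-a\le2$. This gives (2), with $b_0$ depending only on $U,\e_*,\e_0$, and with $t_0$ large.

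(3) The bound $k\le Cw$ follows from the inequality for $\pi$ above \eqref{eq:updown}. Indeed, $\varphi(r)=(1+r^2)^{-(1+\a)/2}$ satisfies $\A_N\varphi\le C\varphi$.

Suppose that $\si$ is plus, and let $n(t)\in\R^m$ be the mean numbers of discrepancies of the various types. Then $n'(t)$ is the mean of the sum over positions of $g(\si'_t)-g(\si_t)$. The number of discrepancies is dominated by a branching process with bounded rates. So omitting the reactions during $[t-\e,t]$ changes $n'(t)$ by $O(\e)$.

Apply Lemma \ref{lem:stir} to the stirring during this interval. Two discrepancies end within the reaction range of each other with probability $o(1)$. Apply it also to the backward paths of a site and its neighbors, and use translation invariance. It follows that, around a discrepancy which ends at $y$, the configuration is asymptotically Bernoulli with densities $S_\e\si_{t-\e}(y)$. For Bernoulli densities $u$, a discrepancy of type $j$ contributes $\partial_jf(u)$ to $n'$.

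After a bounded time $t_1$ these densities are close to $\rho^+$. Hence $n'\le Bn+o(1)$ on $[t_1,t_0]$, where $B$ is a stable cooperative matrix close to $Df(\rho^+)$. The error vanishes as $N\to\infty$, $L_0\to\infty$ and $\e\to0$. Since $n(t_1)\le e^{Ct_1}$, the claim follows for large $t_0$.

(4) Take $\e=\la^2$, and restart \eqref{eq:discrete} from the particle configuration after each unit of time. After the first unit, the solution lies above a bounded translate of $\Phi(0,\cdot)$. By Lemma \ref{lem:hydro}, two consecutive solutions differ by at most $C\e$ at the time $\e$ after the restart. This holds on the whole window, which we shorten by $\e^{-1/\a}$ at each step so that the outside also contributes at most $C\e$.

The barrier has the margin $c\la\gg\e$, so a deficit $C\e$ is recovered within one unit of time and does not accumulate. For small $c_3$, the support of $\chi(\cdot-a(t))$ stays among the cells $|x|\le\la^{-1/4}$. The stated probability follows from the choice of $\theta$.
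\end{proof}

The proof of (4) also works when the field acts on the removal rate, and it tolerates further changes of order $\la^2$ in the rates.

\section{The multiscale scheme}\label{sec:scheme}

From now on $h$ is constant with $|h|\le N^{-40\theta}$, and all times are integers. We omit integer parts. Put $\ga=1+\eta$ and $\beta=1+\a-\eta$, with $\eta>0$ so small that
\begin{equation}\label{eq:exponents}
1<\beta<1+\a<\ga\beta,\qquad 2\a\ga^2<\beta,\qquad \ga(\beta-1)<\beta/2,\qquad \ga^2<3/2 .
\end{equation}
This is possible because $\a<1$. Let $\de\ll\eta$ be small compared with the room in these inequalities. The remaining parameters are chosen in the following order:
$$
\nu\text{ large},\quad \de'\text{ small},\quad a_1\ll a_2\ll a_3\ll a_4\ll A,\quad \kappa\text{ small},\quad N\text{ large}.
$$
Both $\nu$ and $\de'$ depend only on $\a$, and the exponents $q$ will not depend on $\de'$. For $k\ge1$ set
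$$
L_1=e^{\kappa N},\qquad L_{k+1}=L_k^\ga,\qquad T_k=L_k^\beta,\qquad b_k=L_k^{1+\de}.
$$
Since $\kappa$ is small, the errors $e^{-cN}$ of Proposition \ref{prop:base} are smaller than any power of $1/L_1$ that we shall need.

Both \emph{$0$-plus} and \emph{$1$-plus} mean plus. For $k\ge1$, a cell $x$ is \emph{$(k+1)$-plus} if the cells of $[x-L_{k+1},x+L_{k+1}]$ which are not $k$-plus lie in one interval of length $b_k$. We define $k$-minus in the same way, and \emph{pure} means plus or minus.

Being $k$-plus is an increasing property of the cells within distance $2L_k$. An interval which is $j$-plus, with $j<k$, is $k$-plus after we shorten it by $2L_k$ at both ends. By induction,
\begin{equation}\label{eq:density}
\text{if $k\ge2$ and $x$ is $k$-plus, then $9/10$ of $[x-L_k,x+L_k]$ is plus,}
\end{equation}
since the exceptional fraction is at most $C\sum_lb_l/L_{l+1}$. In particular no cell is both $k$-plus and $k$-minus.

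A configuration is a \emph{$k$-front at $x$ in $\La$} if it is $k$-plus on $\La\cap(-\infty,x-b_k]$ and $k$-minus on $\La\cap[x+b_k,\infty)$. The two induction hypotheses are as follows, with $L=L_k$ and $k\ge1$.
\begin{itemize}
\item[(P$_k$)] Let the process be admissible in $[-20L,20L]$ and initially $k$-plus on $[-5L,5L]$, and let $T_k\le t\le3T_k$. At time $t$ it is $k$-plus on $[-L,L]$ with probability at least $1-L^{-A}$. It is $(k-1)$-plus there with probability at least $1-L^{-A/2}$. The same holds for minus.
\item[(F$_k$)] Let the process be admissible in $[-2L^{10},2L^{10}]$, initially $k$-plus on $[-L^{10},-L^{\ga^2}]$ and $k$-minus on $[L^{\ga^2},L^{10}]$. Let $L^4\le t\le3L^4$. With probability at least $1-L^{-A/2}$, it is at time $t$ a $k$-front in $[-L^9,L^9]$ at some $|x|\le t$. For $k=1$ it is even a $0$-front.
\end{itemize}
We put $v=5L_0$, which serves as a bound for all speeds.

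\begin{lem}\label{lem:persist}
Let $0\le j'\le j$, and assume (P$_l$) and (F$_l$) for $1\le l\le j$. Put $M=L_{j'+1}$. Let $L_j^{20}\le t\le M^{a_4}$, and let the process be admissible in $\La$, with $|\La|\le M^{a_4}$. Let $\La'$ be $\La$ shortened by $vt$ at both ends. The following hold with probability at least $1-M^{-a_4}$, and at least $1-e^{-cN}$ if $j=0$. \\
{\rm (1)} If the process is initially $j$-plus on $\La$, it is $j'$-plus on $\La'$ at time $t$. \\
{\rm (2)} Suppose that it is initially a $j$-front in $\La$, even with $20b_j$ in place of $b_j$, at a point $x$ at distance at least $3vt$ from the ends. Then at time $t$ it is a $j'$-front in $\La'$, at some $x'$ with $|x'-x|\le vt$.
\end{lem}

\begin{proof}
For $j=0$, iterate Proposition \ref{prop:base} (1) and (2). For $j\ge1$, iterate (P$_j$) in the bulk and (F$_j$) at the front. Pure intervals lose at most $5L_j\ll T_j$ in each application of (P$_j$).

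Towards the end of the time interval, descend one level at a time. The second part of (P$_l$) gives purity at level $l-1$ outside a gap of half-width $b_l+5L_l\le L_{l-1}^{\ga^2}$. Then (F$_{l-1}$) gives an $(l-1)$-front. The last part of (F$_1$) reaches level $0$. The descent takes less than $L_j^{20}/2$. There are at most $CM^{2a_4}$ applications, each failing with probability at most $M^{-A/4}$.
\end{proof}

\section{Loss of memory}\label{sec:memory}

Discrepancies die out in a pure phase, but they multiply inside droplets. To compare the two effects we need a second, much sparser, sequence of scales. Put
$$
W_0=N^\theta,\qquad W_{i+1}=W_i^\nu,\qquad \bar W_i=W_i\vee L_1 .
$$
Let $j(i)$ be the largest $j\ge0$ with $L_j^{20}\le W_i$. Then $L_{j(i)+1}\ge\bar W_i^{1/20}$.

For a space-time point $z=(n,x)$ let $Q_i(z)=[n-W_i,n]\times[x-W_i,x+W_i]$. Given a set $B_0$ of such points, define
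\begin{equation}\label{eq:Bi}
B_{i+1}=\{z:\ |B_i\cap Q_{i+1}(z)|>W_i^5\}.
\end{equation}
These sets increase with $B_0$. For a process, let $B_0^+$ be the set of $(n,x)$ such that it is not plus on $[x-L_0,x+L_0]$ at time $n$. Let $B_i^+$ be the sets obtained from it by \eqref{eq:Bi}, and define $B_i^-$ similarly.

\begin{lem}\label{lem:sparse}
Assume (P$_l$) and (F$_l$) for $l\le j(i)$. If the process is admissible in $[-2W_i^2,2W_i^2]$ and initially $j(i)$-plus on $[-W_i^2,W_i^2]$, then
$\P((3W_i,0)\in B_i^+)\le\bar W_i^{-a_3}$. If $j(i)=0$, this probability is at most $e^{-cN}$.
\end{lem}

\begin{proof}
The event depends only on $B_0^+$ within distance $2W_i$ of $(3W_i,0)$. If $j(i)=0$, this set is empty except with probability $e^{-cN}$.

Assume the claim for $i$, and suppose that $j(i+1)\ge1$. By Lemma \ref{lem:persist}, the process is $j(i)$-plus on $[-2W_{i+1},2W_{i+1}]$ at all times in $[W_{i+1},3W_{i+1}]$, except with probability $\frac12\bar W_{i+1}^{-a_3}$. To each $(n,x)\in Q_{i+1}(3W_{i+1},0)$ attach the lower process in $[x-2W_i^2,x+2W_i^2]$, started at time $n-3W_i$ from the current configuration. If $(n,x)\in B_i^+$, the same is true for this lower process.

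Split the points into $15W_i^3$ classes, according to $n$ modulo $3W_i$ and $x$ modulo $5W_i^2$. Within a class, lower processes at equal times are conditionally independent, and those at different times use disjoint time intervals. If there are more than $W_i^5$ bad points, some class contains $W_i$ of them. The probability of this is at most
$15W_i^3(9W_{i+1}^2W_i^{-a_3})^{W_i}\le\frac12\bar W_{i+1}^{-a_3}$.
\end{proof}

Now let $\xi,\xi'$ be two copies of the process on $\Z$, driven by the same marks but not necessarily ordered. A \emph{defect} is a site where $\xi'>\xi$. Put $B_0=B_0^+(\xi)\cap B_0^-(\xi')$.

We give each defect at time $n+1$ a parent at time $n$. Remove from $\xi'_n$, one at a time, the defects in cells $x$ with $(n,x)\notin B_0^-(\xi')$. Add the other defects to $\xi_n$, one at a time. The two resulting configurations have no defects. Each coordinate at time $n+1$ depends on finitely many coordinates at time $n$. So a defect at time $n+1$ is affected by one of these single changes, and we call the first such change its parent. By Proposition \ref{prop:base} (3), the mean distribution of the children of a defect is at most $Cw$. Its total mass is at most $1/16$ if the parent lies outside $B_0$.

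For $z=(n,x)$ and $z'=(n',x')$ with $n'>n$, write $z\to_iz'$ if a line of descent leads from $z$ to $z'$ and avoids $B_i$ at all intermediate times.

\begin{prop}\label{prop:memory}
With $q_0=2/\theta$ and $\nu$ large, we have for all $i\ge0$
$$
\P(z\to_iz'\mid\F_n)\le W_i^{q_0}\,e^{-(n'-n)/W_i}\,w(x'-x).
$$
\end{prop}

\begin{proof}
Split a convolution according to whether $|y|\le(R+|x|)/2$ or not. For $0\le k\le Cw$ and $R\ge1$ this gives
\begin{equation}\label{eq:conv}
\sum_yk(y)w_R(x-y)\le\Big(4\sum_yk(y)+CR^{-\a}\Big)w_R(x).
\end{equation}
Thus, for a large constant $R$, every step outside $B_0$ contracts $w_R$ by the factor $1/2$. A cell contains at most $CN$ defects, so the case $i=0$ follows.

Assume the claim for $i$, and write $W=W_{i+1}$. Cut a line which avoids $B_{i+1}$ at its visits to $B_i$. This gives legs of the form $y\to_iy'$. Call a leg \emph{long} if its duration or its displacement is at least $W^{1/2}$.

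For a point $y$, let $K(y)$ consist of $y$ and the points of $B_i\setminus B_{i+1}$ which are not earlier than $y$ and are within distance $W/4$ of it. Applying \eqref{eq:Bi} at the latest of these points gives $|K(y)|\le W_i^5+1$. For the same reason, a run of short legs contains at most $W_i^5$ cut points. Hence a run which starts at $y$ stays in $K(y)$. Whether a point belongs to $K(y)$ is known at the time of that point.

For $y=(s,x_y)$ put $\varphi(y)=e^{-(n'-s)/W}w_W(x'-x_y)$. This function varies by a bounded factor on $K(y)$. The induction hypothesis and \eqref{eq:conv} give
$$
\E\Big[\sum_{y'\in K(y)}\ \sum_{y'':\ y'\to_iy''\text{ long}}\varphi(y'')\ \Big|\ \F_s\Big]
\le CW_i^{q_0+6}W^{-\a/2}\varphi(y)\le\tfrac12\varphi(y).
$$
We apply this to all the long legs other than the last leg of the line. The last leg, from a point of $K(y)$ to $z'$, contributes at most $CW_i^{q_0+5}W^2\varphi(y)$. Summing over the number of long legs bounds the probability by $W^3\varphi(z)$, which is enough.
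\end{proof}

\section{The position of a front}\label{sec:position}

In this section and the next, we fix $k\ge1$ and assume (P$_l$) and (F$_l$) for $l<k$. Write $L=L_k$ and $T=T_k$. Let $i_*$ be the largest $i$ with $W_i\le L^{\de'}$, and put
$$
\ell=W_{i_*},\qquad j=j(i_*)<k,\qquad \tau=\ell^3,\qquad r_i=W_i^{a_1},\qquad R_i=W_i^{a_2}.
$$
We choose $\de'$ so that $\ell^q\le L^{\de/4}$ for all the exponents $q$ below. On the other hand $\ell\ge L^{\de'/\nu}$. So $\ell$ is exponentially large in $N$, and $r_{i_*-1}$ is as large a power of $L$ as we wish.

Define an increasing function $X$ and its evolution under the process on $\Z$ by
$$
X(\si)=\frac12\sum_{-L^6<x\le L^6}\big(1_{\{x\text{ is $j$-plus}\}}-1_{\{x\text{ is $j$-minus}\}}\big),\qquad F_t(\xi)=\E_\xi X(\xi_t).
$$
The \emph{step} is the configuration which is full on the cells $x\le0$ and empty elsewhere. Let $V(t)=V_k(t)$ be the value of $F_t$ at the step. In a symmetric model with $h=0$, reflection and the exchange of particles and holes give $V\equiv0$.

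\subsection{Comparison of two fronts}

Let $\G_i(x_0)$ be the set of initial states from which the following event has probability at least $1-\bar W_i^{-a_2}$. For every $(n,x)$ with $n\ge0$ and
\begin{equation}\label{eq:cone}
2vn+W_i^3\le|x-x_0|\le R_i ,
\end{equation}
the cell $x$ is $j(i)$-plus at time $n$ and $(n,x)\notin B_i^+$ if $x<x_0$, and the same holds with minus if $x>x_0$. Put
$$
\G_{\ge i_0}(x_0)=\bigcap_{i_0\le i\le i_*}\G_i(x_0),\qquad \G(x_0)=\G_{\ge i_*-1}(x_0).
$$
The step belongs to $\G_{\ge0}(0)$. To see this, compare it on the left with a lower process started from the full configuration at time $-4W_i$, and use Lemmas \ref{lem:persist} and \ref{lem:sparse}. The right side is symmetric. Also, by Proposition \ref{prop:base} (1), a $0$-front at $x_0$ in $[x_0-2R_0,x_0+2R_0]$ belongs to $\G_0(x_0)$.

\begin{prop}\label{prop:compare}
Let $\tau\le t\le L^5$ and $|x_0|\le2vL^5$. \\
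{\rm (1)} If $i_0<i_*$ and $\xi\in\G_{\ge i_0}(x_0)$, then $|F_t(\xi)-x_0-V(t)|\le2W_{i_0}^4$. \\
{\rm (2)} If $\xi,\xi'\in\G(x_0)$, then $|F_t(\xi)-F_t(\xi')|\le\ell^q\Psi+L^{-10}$. Here $\Psi$ is the sum of $w(x-x_0)$ over the cells $x$ in which $\xi$ and $\xi'$ differ.
\end{prop}

\begin{proof}
On the event defining $\G_{i_*}(x_0)$, the cells near $\pm L^6$ are pure at time $t$. A translation by $O(L^5)$ then changes $X$ by exactly its length. So we may assume that $x_0=0$, up to an error $L^{-20}$. It suffices to bound $F_t(\xi')-F_t(\xi)$ from above for $\xi,\xi'\in\G_{\ge i_0}(0)$. In (1) one of the two is the step, and in (2) we take $i_0=i_*-1$.

Run the two processes with the same marks through stages $i=i_0,\dots,i_*$, of durations $W_i^2$. Stage $i$ \emph{fails} if at its end there is a defect in $[-r_i,r_i]$. At the start of stage $i>i_0$, we translate $\xi'$ to the left by $W_i^4$ if the previous stage failed. At the start of stage $i_0$ we make this translation in case (1) only. Since the marks are translation invariant, undoing the translations gives a copy of the process started from $\xi'$.

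Work on the events defining $\G_i(0)$ for the two copies. Construct $B_i$ from the points of $B_0$ in the current stage. It is contained in $B_i^+(\xi)$ and in the translate of $B_i^-(\xi')$. Hence its points with $|x|\le R_i/2$ lie in the zone $|x|\le3W_i^3$. If the stage began with a translation, there are no such points at all.

Follow the line of a defect backwards, until its last visit to $B_i$ or until the start of the stage, and apply Proposition \ref{prop:memory}. Lines which come from the start of the stage, or from $|x|>R_i/2$, cause a failure with probability at most
$r_iW_i^q(e^{-W_i}+R_i^{-\a})$. Any other failure requires a defect in the zone, in a stage without translation. Apply the same argument to the first defect in the zone. Its appearance has conditional probability at most $W_i^q(\Psi_i+R_i^{-\a})$, where $\Psi_i$ is the sum of $w$ over the cells containing defects at the start of the stage. Altogether,
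$$
\P(\text{stage $i$ fails})\le r_i^{-1}+W_i^q\,\E[\Psi_i\,;\ \text{no translation at stage }i].
$$
For $i>i_0$, the absence of a translation implies $\Psi_i\le Cr_{i-1}^{-\a}$. So the right side is at most $r_{i-1}^{-\a/2}$. Since $a_1$ is large, the mean total translation is at most $W_{i_0}^4+1$ in case (1). In case (2) it is at most $\ell^q\Psi+L^{-20}$.

After the last stage, use the same argument up to time $t$, with the zone $|x|\le2L^6$. Except with probability $L^{-30}$, the last stage succeeds and no defect enters this zone afterwards. Then $X(\xi'_t)\le X(\xi_t)$ for the translated process. Undoing the translations proves both claims.
\end{proof}

\subsection{Typical configurations}

Let $L\le D'\le L^2$. Let $\Pi$ fill the cells $x<-D'/4$ and empty the cells $x>D'/4$. Put $s_0=W_0^{25}\le W_1$. We call $\xi$ \emph{sensitive at $x_0$} if it is a $0$-front at $x_0$ in $[x_0-R_1,x_0+R_1]$ and
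$$
\P_\xi\big(\xi_{s_0}\in\G_{\ge1}(x')\text{ for all }|x'-x_0|\le vs_0\big)\ge1-1/L_1 .
$$

\begin{lem}\label{lem:typical}
Let $\om$ be admissible in $[-D'/2,D'/2]$, and initially a $j$-front there at $x$, with $|x|\le D'/9$. Let $\tau\le n\le2\tau$, and let $\xi$ be the process on $\Z$ started from $\Pi\om_n$ and driven by the subsequent marks. \\
{\rm (1)} With probability at least $1-L^{-1000}$, there is $|x'-x|\le\tau^2$ such that $\Pi\om_n$, $\Pi\om_{n+1}$ and $\xi_1$ all belong to $\G(x')$. For $k=1$ the probability is at least $1-e^{-cN}$, with $c$ independent of $\kappa$. \\
{\rm (2)} With probability at least $1-L_1^{-2}$, $\Pi\om_n$ is sensitive at some $x_0$ with $|x_0-x|\le\tau^2$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:persist} for $i=i_*,i_*-1,\dots,1$ in turn. It gives points $x_i$ such that $\om$ is a $j(i)$-front at $x_i$ at time $n-4W_i$, in the interval
$$
[x_i-3R_i,x_i+3R_i]\cap[-3D'/8,3D'/8].
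$$
They satisfy $|x_{i_*}-x|\le2v\tau$ and $|x_i-x_{i+1}|\le4vW_{i+1}$. The choice of $x_i$ fails with probability at most $\bar W_i^{-a_3}$.

Project at time $n$ or $n+1$, and continue with the process on $\Z$. Count time from an instant at most $W_1$ after the projection. Fix a point of the region \eqref{eq:cone}, for a center within $2W_i^2$ of $x_i$. Lemmas \ref{lem:persist} (1) and \ref{lem:sparse}, started at time $n-4W_i$, show that this point has the required property except with probability $C\bar W_i^{-a_3}$.

The projection does not interfere with this. To the left of the front it only adds particles. Near any cell to the left of $-D'/3$, the projected process also dominates the process started from the full configuration at time $0$. Up to time $n+\tau$, each cell is covered by one of these two comparisons, in an interval of length $\tau^2\ll D'$. For later times we start from the purity known at time $n+\tau/2$. The right side is symmetric.

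Take a union bound over the region and apply Markov's inequality. For each $i_0\ge1$ and each instant as above, the configuration belongs to $\G_{\ge i_0}(x')$ for all $|x'-x_{i_0}|\le W_{i_0}^2$, except with probability $\bar W_{i_0}^{-a_2}$. The choice $i_0=i_*-1$ gives (1). For $k=1$ all the errors used are of the form $e^{-cN}$.

For (2) take $i_0=1$ and use Markov's inequality once more. Since $j(1)=0$, the front at $x_1$ is a $0$-front. It remains one until time $n$, by Proposition \ref{prop:base}.
\end{proof}

\begin{lem}\label{lem:linear}
For $\tau\le t\le3T_{k+1}$ we have $|V(t)-tV(T)/T|\le\ell^q(1+t/T)$.
\end{lem}

\begin{proof}
Start from the step, and let $\tau\le t\le L^5$. We use the preceding proof without the projection. Except with probability $L^{-100}$, the process is at time $t$ a $j$-front in $[-L^7,L^7]$, and belongs to $\G(x')$ for some $x'$ within $\tau^2$ of the front. Then $X=x'+O(\ell^q)$. Proposition \ref{prop:compare} (1) and the Markov property give
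$$
|V(t+t')-V(t)-V(t')|\le\ell^q\qquad(t,t'\ge\tau,\ t+t'\le L^5).
$$
Hence $V(tT)$ is within $T\ell^q$ of $TV(t)$ and within $t\ell^q$ of $tV(T)$.
\end{proof}

\subsection{Response to a single particle}

\begin{prop}\label{prop:response}
Let $\xi$ be sensitive at $x_0$, with $|x_0|\le L^2$, and let $2\tau\le t\le L^5$. Let $\xi'$ be obtained by filling an empty site $z$ of type $1$ in cell $x$. Then
$$
F_t(\xi')-F_t(\xi)\ge\exp(-N^{1-\theta})\,w(x-x_0).
$$
Emptying an occupied site of type $1$ lowers $F_t$ by at least the same amount.
\end{prop}

\begin{proof}
Put $\la=W_0^{-20}$, so that $s_0=\la^{-5/4}$ and $|h|\le\la^2$. Let $\mathcal W$ be the set of sites of type $1$, other than $z$, in the cells within distance $W_0^5$ of $x_0$. Let $\P^0$ be the law of the marks during $[0,s_0]$, conditioned on the event that none touches $z$. This event has probability at least $\exp(-CN^\a s_0)$.

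For real $r\in[0,s_0]$, obtain $\mathbb Q^r$ from $\P^0$ by changing the creation rate in $\mathcal W$ by $+\la$ before time $r$ and by $-\la$ after it. Then
\begin{equation}\label{eq:girsanov}
\E^0\big[(d\mathbb Q^r/d\P^0)^2\big]\le\exp(C\la^2|\mathcal W|s_0)\le\exp(CN^{1-10\theta}).
\end{equation}

Let $Y$ be $F_{t-s_0}(\xi_{s_0})-V(t-s_0)-x_0$, truncated to $[0,1]$. Under the original law, except with probability $2/L_1$, the configuration $\xi_{s_0}$ is a $0$-front at some $x'$ and belongs to $\G_{\ge0}(x')$. Since $L_1=e^{\kappa N}$, the Cauchy-Schwarz inequality and \eqref{eq:girsanov} show that this remains true under $\mathbb Q^r$, with probability tending to one.

By Proposition \ref{prop:base} (4), with probability tending to one, $x'-x_0\ge cW_0^5$ under $\mathbb Q^{s_0}$ and $x'-x_0\le-cW_0^5$ under $\mathbb Q^0$. Here the conditioning at $z$ is harmless because $N^\a s_0\ll N^{(1+\a)/2}$. Proposition \ref{prop:compare} (1) with $i_0=0$ now gives $\mathbb Q^{s_0}[Y]-\mathbb Q^0[Y]\ge1/2$.

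Let $\nabla_{r,y}Y\in[0,1]$ be the increase of $Y$ caused by one extra creation mark at $(r,y)$. We have $\frac d{dr}\mathbb Q^r[Y]=2\la t_0\sum_{y\in\mathcal W}\mathbb Q^r[\nabla_{r,y}Y]$. Using \eqref{eq:girsanov} and the Cauchy-Schwarz inequality again,
\begin{equation}\label{eq:pivotal}
\int_0^{s_0}\sum_{y\in\mathcal W}\E^0[\nabla_{r,y}Y]\,dr\ge\exp(-CN^{1-10\theta}).
\end{equation}

Now drive $\xi$ and $\xi'$ by the same marks, under the original law. Consider the event that the only mark touching $z$ in $[0,s_0]$ is a jump mark $z\to y$ with $y\in\mathcal W$, at some time $r$. This mark has no effect on $\xi$, in which $z$ is empty. After it, $\xi'$ dominates the process $\xi$ with an extra creation mark at $(r,y)$. Off this event we use $\xi'\ge\xi$. Therefore
$$
F_t(\xi')-F_t(\xi)\ge c\,e^{-CN^\a s_0}\int_0^{s_0}\sum_{y\in\mathcal W}N^\a p(y-z)\,\E^0[\nabla_{r,y}Y]\,dr .
$$
Since $p(y-z)\ge N^{-q}w(x-x_0)$, the claim follows from \eqref{eq:pivotal}. For the second claim, change the removal rate and use the marks $y\to z$.
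\end{proof}

\section{Motion of fronts}\label{sec:motion}

We now also assume the balance condition
\begin{equation}\tag{C$_k$}
|V_k(T_k)|\le\sqrt{T_k}.
\end{equation}
For an interval $I$, let $3I$ be the concentric interval which is three times as long.

\begin{prop}\label{prop:motion}
Let $T\le t\le3T$, and let $I$ have length $D'\in[L,L^2]$. Let $\si$ be admissible in $3I$ and initially $j$-plus on $I$. Each statement below holds with probability at least $1-L^{-100}$, and at least $1-L^{-2A}$ if $k=1$. \\
{\rm (1)} At all times in $[2\tau,t]$, $\si$ is $j$-plus on $I$ shortened at both ends by
$$
\De_-=L^\de\big(\sqrt T+TD'^{-\a}\big).
$$
Suppose further that $D'=DL^{3\de/\a}$ with $L\le D\le3L^{\ga^2}$, and put $\De_+=L^{-\de}TD^{-\a}$. Let $I'$ be an interval of length $D'$ at distance $\Gamma\le D$ to the right of $I$, and let $\si$ be admissible in $3I'$. \\
{\rm (2)} If $\si_0$ is $j$-plus on $I'$, then at time $t$ the interval in {\rm (1)} can be extended to the point $\De_+$ beyond the right end of $I$. \\
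{\rm (3)} If $\si_0$ is $j$-minus on $I'$, then at time $t$ there are a $j$-plus and a $j$-minus interval, containing the middle halves of $I$ and $I'$, at distance at most $\max\{\Gamma-\De_+,2b_j\}$ from each other.
\end{prop}

\begin{proof}
By \eqref{eq:exponents}, $\De_-\ll L$. In (2) and (3) we also have $\De_-\le2L^{-\de}\De_+$ and $L^\de\De_+\ll L$. Place the right end of $I$ at $0$. Exceptional events will have probability at most a large negative power of $L$, or at most $e^{-cN}$ when $k=1$. We discard them as they arise.

\emph{Step 1: a minorant.} Let $\om\le\si$ be the lower process in $3I$, started from $\si_0$ on $I$ and from $0$ elsewhere. For (2) and (3) we modify it by \emph{insertions} at times $n\in3\tau\mathbb N$, $n\le t/2$. An insertion fills one site of type $1$ at which $\si_n>\om_n$, so it preserves $\om\le\si$. We write $\om_n$ for the state just before the insertion.

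Initially $\om$ is an \emph{island}: it is $j$-plus between two $j$-fronts and $j$-minus outside them. Apply Lemma \ref{lem:persist} over periods of length between $\tau$ and $2\tau$. Near and beyond the ends of $3I$, use that $\om$ lies below the upper processes. A period contains at most one insertion, which is handled by Lemma \ref{lem:insert}. Thus $\om$ is an island at all times $n\ge\tau$, as long as neither front has moved by $D'/10$. We stop if one of them does.

Let $x_n$ be the position of the right front. It is determined up to $2b_j$, and $|x_{n+1}-x_n|\le\tau^2$. The rule for insertions is as follows. We insert at an allowed time $n$ if $\Pi\om_n$ is sensitive at a point within $\tau^2$ of $x_{n-\tau}$, and there is a site of type $1$ with $\si_n>\om_n$ within the same distance. We make at most $n_*=L^{\de/2}\De_+$ insertions. Let $N_n$ be the number made before time $n$.

\emph{Step 2: an approximate martingale.} For $2\tau\le n\le t$ put $H_n=F_{4T-n}(\Pi\om_n)$. By Lemmas \ref{lem:typical} and \ref{lem:insert} and Proposition \ref{prop:compare} (1),
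\begin{equation}\label{eq:H}
H_n=x_n+V(4T-n)+O(\ell^q).
\end{equation}
Lemma \ref{lem:linear} and (C$_k$) give $|V(4T-n)|\le4\sqrt T+\ell^q$ and $|H_{n+1}-H_n|\le\ell^q$.

Let $\xi$ be the process on $\Z$ started from $\Pi\om_n$, with the insertion at time $n$ included if there is one. Without an insertion, $\E[F_{4T-n-1}(\xi_1)\mid\F_n]=H_n$. With one, this conditional mean is at least $H_n+\ell^{-q}$, by Proposition \ref{prop:response}.

Both $\xi$ and $\om$ are admissible in $[-D'/4,D'/4]$ and start from the same values there. By \eqref{eq:updown}, the quantity $\Psi$ for the pair $\xi_1,\Pi\om_{n+1}$ has conditional mean at most $\ell^qD'^{-\a}$. By Lemmas \ref{lem:typical} and \ref{lem:insert}, both belong to the same set $\G(x')$. So Proposition \ref{prop:compare} (2) gives
$$
\ell^{-q}(N_{n+1}-N_n)-\ell^qD'^{-\a}\le\E[H_{n+1}-H_n\mid\F_n]\le\ell^q(N_{n+1}-N_n)+\ell^qD'^{-\a}.
$$
The exceptional events do not affect these bounds. Indeed $|H_n|\le L^6$, and by Markov's inequality their conditional probabilities are at most $L^{-20}$ for all $n$, outside another exceptional event.

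Truncate the increments at $\ell^q$, apply the maximal form of Azuma's inequality, and use \eqref{eq:H}. We obtain
\begin{equation}\label{eq:position}
\ell^{-q}N_n-\De_-/2\le x_n\le\ell^qN_n+\De_-/2,\qquad2\tau\le n\le t .
\end{equation}
The mirror argument, without insertions, controls the left front. Both displacements are $o(L)$, so the stopping does not occur. Taking no insertions proves (1). Moreover, if $N_t=n_*$, then $x_t\ge3\De_+$.

\emph{Step 3: the probability of an insertion.} Let $n$ be an allowed time, with $N_n<n_*$. Call $\om$ \emph{ready} if, given $\F_{n-1}$, the sensitivity condition in the rule holds with probability at least $1-1/L_1$. By Lemma \ref{lem:typical} (2) and Markov's inequality, $\om$ is ready with probability at least $9/10$, given $\F_{n-\tau}$.

At time $n-1$, choose a site $z$ of type $1$, empty in $\om$, within distance $\tau^2$ of $x_{n-\tau}$. It exists by \eqref{eq:density}. Call a site $y\ne z$ of type $1$ a \emph{source} if $\si_{n-1}>\om_{n-1}$ at $y$. For a source $y$, consider the event that the only mark touching $y$ or $z$ during $[n-1,n]$ is one jump mark $y\to z$. These events are disjoint, and each has probability at least $c\,e^{-CN^\a}N^\a p(y-z)$.

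On such an event $\si_n>\om_n$ at $z$. The mark has no effect on $\om$, so $\om_n$ has the law that it has when no mark touches $y$ or $z$. If $\om$ is ready, the sensitivity condition fails under this law with probability at most $e^{CN^\a}/L_1\le1/2$. Thus, when $\om$ is ready,
\begin{equation}\label{eq:sources}
\P(\text{insertion at time }n\mid\F_{n-1})\ge\ell^{-1}N^\a\sum_{\text{sources }y}p(y-z).
\end{equation}

\emph{Step 4: proof of (2).} On the cells $[2D,3D]$, the process $\si$ is $j$-plus by (1) applied to $I'$, while $\om$ is $j$-minus. By \eqref{eq:density} these cells contain $cND$ sources. So the right side of \eqref{eq:sources} is at least $\ell^{-q}D^{-\a}$. There are $T/(7\tau)$ allowed times, and $T\ell^{-q}D^{-\a}\gg n_*$. By the Chernoff bound $N_t=n_*$, and (2) follows from \eqref{eq:position}.

\emph{Step 5: proof of (3).} Construct in the same way a majorant $\zeta\ge\si$ from $I'$. It is a minus island, modified by removals. Let $x'_n$ be the position of its left front.

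Suppose first that $x'_n-x_n\le20b_j$ at some time $2\tau\le n\le t/2$. Then $\si$ satisfies the hypothesis of Lemma \ref{lem:persist} (2) between the midpoints of $I$ and $I'$. Apply that lemma over successive periods of length between $\tau$ and $2\tau$. The purity lost at the ends of the window is restored by $\om$ and $\zeta$. Hence $\si_t$ is a $j$-front, and (3) holds.

As long as this has not happened, the middle half of $[x_n,x'_n]$ is $j$-minus for $\om$ and $j$-plus for $\zeta$. It contains $cN(x'_n-x_n)$ sites of type $1$ with $\zeta>\om$. Each of them is a source for $\om$ or for $\zeta$, according to the value of $\si$. Also $x'_n-x_n\le2D$. Both processes are ready with probability at least $8/10$. By \eqref{eq:sources}, one of them is then modified with probability at least $\ell^{-q}D^{-\a}$.

So one of the two reaches $n_*$ modifications, and its front advances by $3\De_+$. The other front retreats by at most $\De_-$. This proves (3).
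\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The induction step}

\begin{lem}\label{lem:induction}
Assume (P$_l$) and (F$_l$) for $l<k$, and (C$_k$). If $k\ge2$, assume also (P$_k$). Then (P$_k$), (F$_k$) and (P$_{k+1}$) hold.
\end{lem}

\begin{proof}
Keep the notation of Section \ref{sec:position}, and put $L'=L_{k+1}$, $T'=T_{k+1}$. For $k=1$, (P$_1$) follows from Proposition \ref{prop:motion} (1) with $I=[-5L,5L]$. So (P$_k$) holds in all cases.

Divide time into steps of lengths between $2T$ and $3T$. We keep a \emph{record} of disjoint intervals on which the process is known to be pure. The record is \emph{coarse} if they are pure at level $k$, and \emph{fine} if they are pure at level $j$. The bounded gaps between them are called \emph{holes}.

In each step we make a \emph{trial}. If the record is coarse, we apply the second parts of (P$_k$), \dots, (P$_{j+1}$) in succession. This gives a fine record, with the intervals shortened by $10L$. If the record is fine, we apply Proposition \ref{prop:motion}: part (1) to overlapping subintervals, and part (2) or (3) at the holes. A trial fails with conditional probability at most $L^{-80}$. There are at most $L^4$ steps, so at most $A$ trials fail, except with probability $L^{-3A}$.

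An \emph{error} occurs at $x\in L\Z$ in a step if the process is $k$-plus on $[x-5L,x+5L]$ at its start, but the lower process in $[x-20L,x+20L]$ is not $k$-plus on $[x-L,x+L]$ at its end. Errors for minus are defined with upper processes. By (P$_k$), an error has conditional probability at most $L^{-A}$. If a trial fails in a step without errors, we still have a coarse record, with the intervals shortened by $10L$. So failed and coarse trials cost $CL$ in total.

\emph{Proof of (F$_k$).} There are no errors, except with probability $L^{q-A}$. There is one hole, and we use part (3) with $D=3L^{\ga^2}$. Each successful fine trial reduces the hole by $\De_+$, until its length is $2b_j$. This takes a time at most $CL^\de D^{1+\a}\le L^4/2$. At time $t$ the hole has length at most $CL\le b_k$. The intervals lose at most $CL\ll T$ per step. So they still reach $\pm L^9$, and the hole is within distance $t$ of the origin. For $k=1$ no trial fails, except with probability $L^{q-2A}$, and we obtain a $0$-front.

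\emph{Proof of (P$_{k+1}$).} Only errors for plus are relevant. Errors in the same step at distance more than $50L$ are conditionally independent. Thus, except with probability $L^{q-2A}\le\frac12L'^{-A}$, all errors occur in one step and within one interval of length $50L$. After that step we have a coarse record with one additional hole, of length at most $CL$.

The initial record covers $[-5L',5L']$ apart from five holes of length at most $b_k$. At time $0$, and again after the step with errors, we regroup it. There are at most seven intervals, and the holes are shorter than some $D_0\in[b_k,L^{1+q\de}]$. Among the eight values $D=20D_0L^{4n\de/\a}$, $0\le n\le7$, there is one for which no interval has length in $[D/20,3D')$, where $D'=DL^{3\de/\a}$. Discard the intervals shorter than $D/20$. The holes are then shorter than $2D/3$, and the intervals are longer than $3D'$.

Part (2) now reduces every hole by $\De_+$ in each successful fine trial. In the absence of further errors, all holes close within a time
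$$
CL^\de D^{1+\a}\le L^{1+\a+q\de}\le T'/3 ,
$$
by \eqref{eq:exponents}. Meanwhile the two outer ends retreat by at most $D$, since $\De_-\ll\De_+$. So the intervals stay longer than $D'$. When there are no holes we use part (1) with length $L'$. In these steps the outer ends retreat in total by at most
$$
CL^\de\big(T'T^{-1/2}+T'L'^{-\a}\big)=o(L'),
$$
again by \eqref{eq:exponents}. Hence the record always spans $[-3L',3L']$.

If there is no error, or if the errors occur before the initial holes have closed, no hole is left at time $t\ge T'$. Otherwise there is at most one hole, and its length never exceeds $CL\le b_k/2$. In both cases the process is $(k+1)$-plus on $[-L',L']$ at time $t$. The probability of any error is at most $L^{q-A}\le\frac12L'^{-A/2}$. Without errors the process is $k$-plus on this interval, which gives the second part of (P$_{k+1}$).
\end{proof}

\subsection{Choice of the field}

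In the symmetric case with $h=0$, (C$_k$) holds for all $k$. In general we construct nested closed intervals $J_k$ of fields with the following property: (C$_k$) holds on $J_k$, and $V_k(T_k)$ equals $-\sqrt{T_k}$ and $\sqrt{T_k}$ at its two ends. The function $h\mapsto V_k(T_k)$ is continuous, being the mean of a local function at a finite time.

Let $\la=N^{-40\theta}$ and $h=\la$. Except with probability $e^{-cN}$, the process started from the step is a $0$-front in $[-L_1^7,L_1^7]$ at all times up to $T_1$. By Proposition \ref{prop:base} (4), its position has conditional mean increment at least $1$ over each period of length $\la^{-5/4}$. Hence $V_1(T_1)\ge\frac12\la^{5/4}T_1>\sqrt{T_1}$. Similarly $V_1(T_1)<-\sqrt{T_1}$ for $h=-\la$. By continuity we find $J_1\subset[-\la,\la]$.

Suppose that $J_k$ has been constructed. On $J_k$, Lemma \ref{lem:induction} gives (P$_l$) and (F$_l$) for $l\le k$. Start from the step. By Lemma \ref{lem:persist}, at time $T_{k+1}$ the process is a front in $[-L_{k+1}^7,L_{k+1}^7]$ at both of the levels used to define $V_k$ and $V_{k+1}$. The two positions differ by $O(L_k^\de)$, by \eqref{eq:density}. With Lemma \ref{lem:linear}, we get at the ends of $J_k$
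$$
V_{k+1}(T_{k+1})=V_k(T_{k+1})+O(L_k^\de)=\pm(1+o(1))\,T_{k+1}/\sqrt{T_k}.
$$
These values have opposite signs and exceed $\sqrt{T_{k+1}}$ in absolute value. By continuity we find $J_{k+1}\subset J_k$. Let $h_N\in\bigcap_kJ_k$.

\subsection{The stationary measures}

For $h=h_N$, Lemma \ref{lem:induction} gives (P$_k$) for all $k$. Start from the full configuration, which is $k$-plus everywhere. Apply the second parts of (P$_k$), (P$_{k-1}$), \dots, (P$_1$) in succession. At time $T_1+\dots+T_k$, the process is plus on $[-L_1,L_1]$ with probability at least
$$
1-\sum_{l\ge1}L_l^{-A/2}\ge1-e^{-cN}.
$$
By attractiveness, its law converges to the maximal stationary measure $\mu_N^+$, which is translation invariant \cite{Li}. Letting $k\to\infty$, we see that $[-L_1,L_1]$ is plus with $\mu_N^+$-probability at least $1-e^{-cN}$. In the same way it is minus with that probability under the minimal stationary measure $\mu_N^-$. So $\mu_N^+\ne\mu_N^-$.

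Finally, start from $\mu_N^\pm$ and apply Lemma \ref{lem:hydro} over a long fixed time. As in the proof of Proposition \ref{prop:base} (1), the solution is then arbitrarily close to $\rho^\pm$ near the origin. By stationarity, the densities of $\mu_N^\pm$ tend to $\rho^\pm$. \qed

\section{Proof of the corollaries}\label{sec:examples}

\begin{proof}[Proof of Corollary \ref{cor:one}]
An attractive creation rate is a nonnegative combination of indicators of increasing events, and a removal rate is such a combination for decreasing events. This gives the maps in (A1). Condition (A2) is part of the hypothesis. Cabr\'e and Sire \cite{CS} proved that $\A U=G'(U)$ has a strictly monotone solution connecting $\rho^-$ and $\rho^+$, with two bounded derivatives, if and only if $G'(\rho^\pm)=0$ and $G>G(\rho^-)=G(\rho^+)$ on $(\rho^-,\rho^+)$. This gives (A3). In the example, the reaction term for the magnetization $s$ is $2(2g-1)s-2g^2s^3$.
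\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
Exchange particles and holes of type $2$. All the reactions become increasing maps, (A1) holds, and the model is symmetric. In the original densities,
$$
f_1(u_1,u_2)=\la_0+\la_1u_1(\varsigma-u_1)-Ku_1u_2,\qquad f_2(u_1,u_2)=f_1(u_2,u_1).
$$
For $\Sigma=u_1+u_2$ and $\Omega=u_1-u_2$, the equation $\dot u=f(u)$ reads
$$
\dot\Omega=\la_1(\varsigma-\Sigma)\Omega,\qquad
\dot\Sigma=2\la_0+\la_1\varsigma\Sigma-\frac{K+\la_1}2\Sigma^2+\frac{K-\la_1}2\Omega^2 .
$$
By the condition on $K$ there are three zeros. One has $\Omega=0$ and $\Sigma=\Sigma_0<\varsigma$. The other two have $\Sigma=\varsigma$ and $\Omega\ne0$. At these two, the Jacobian has trace $-K\varsigma<0$ and determinant $\la_1(K-\la_1)\Omega^2>0$. This gives (A2).

For (A3) we look for a solution $u_1=u$, $u_2=\check u$, where $\check u(r)=u(-r)$. For $\e>0$ and large $M$, the map
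$$
u\mapsto(M-\A)^{-1}\big[Mu+f_1(u,\check u)+\e(1-u)1_{\{r<0\}}\big]
$$
preserves the set of nonincreasing functions with values in $[0,1]$. This set is convex and compact in $L^1_{\rm loc}$. So the map has a fixed point $u^\e$, and $u^\e<1$. Along a subsequence, $u^\e$ converges to a nonincreasing solution of $\A u+f_1(u,\check u)=0$.

Suppose that $u$ is constant. Then $u=\Sigma_0/2$, and the convergence is locally uniform. The odd function $\Omega=u^\e-\check u^\e$ is nonnegative on $r<0$, where it satisfies
$$
-\A\Omega=\la_1(\varsigma-u^\e-\check u^\e)\Omega+\e(1-u^\e).
$$
Let $\varphi$ be a smooth bump, positive exactly on $(-2,-1)$. For $r<0$ outside this open interval, $\A\varphi(r)-\A\varphi(-r)>0$. Hence $\A\varphi(r)-\A\varphi(-r)\ge-C\varphi(r)$ for all $r<0$. Testing the equation against $\varphi_R=\varphi(\cdot/R)$ gives, for small $\e$,
$$
\frac{\la_1(\varsigma-\Sigma_0)}2\int\Omega\varphi_R+\e\int(1-u^\e)\varphi_R\le CR^{-\a}\int\Omega\varphi_R .
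$$
This is impossible for large $R$.

So $u$ is not constant, and $(u(-\infty),u(+\infty))$ is the zero of $f$ with $\Omega>0$. Iterating the smoothing property of $(M-\A)^{-1}$ shows that $u$ is smooth with bounded derivatives. Finally, $U=(u,1-\check u)$ satisfies $U'\le0$, and $U'$ solves the linearized system, which is cooperative. At a zero of $U_i'$ we would have $\A U_i'<0$, contradicting this system. Thus $U'<0$ and (A3) holds. Theorem \ref{thm:main} (2) completes the proof.
\end{proof}

\end{document}
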